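\documentclass[11pt]{amsart}

\usepackage{amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{{\bf R}}
\newcommand{\Ts}{T^{\star}}
\newcommand{\ep}{\epsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The slowest blow-up for the quintic NLS in 1d]
{The slowest blow-up and its mass for the quintic nonlinear
Schr\"odinger equation in 1d}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study finite time blow-up for the focusing quintic nonlinear Schr\"odinger
equation (NLS) on $\R$, with no restriction on the mass and no symmetry. For data in
$H^{s}$, $s>0$, we prove that
$$\int_{0}^{t}\!\!\int |u|^{6}\geq \Big(\frac{3\sqrt3}{8}-o(1)\Big)\,
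|\log(\Ts-t)|\,\log|\log(\Ts-t)| .$$
The constant is attained by the log-log collapse of the ground state, which is therefore
the slowest possible one. For $H^{1}$ data we also describe the case of equality. Such a
solution blows up at one point, concentrates exactly the mass of the ground state, and is
asymptotically a rescaled ground state plus a fixed $L^{2}$ function. The main tool is a
new monotonicity formula in the mass coordinate, valid for large solutions.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about the speed of collapse, and the amount of mass that collapses, for the
focusing quintic NLS
\begin{align}\label{nls}\begin{split}
&iu_{t}+u_{xx}+|u|^{4}u=0,\\
&u(0,x)=u_{0}(x)\in H^{s}(\R).
\end{split}\end{align}
The problem has a local theory for every $s\geq0$, \cite{cw,tc}. We write $[0,\Ts)$ for
the maximal forward lifespan. The $L^{2}$ norm is preserved by the flow and by the scaling
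$u\mapsto\lambda^{1/2}u(\lambda^{2}t,\lambda x)$, and $H^{1}$ solutions conserve
$$E(u)=\frac12\int|u_{x}|^{2}dx-\frac16\int|u|^{6}dx .$$
The threshold for blow-up is the mass of the ground state
$Q=3^{1/4}(\cosh 2x)^{-1/2}$, \cite{mw,do}, for which
$$\|Q\|_{L^{2}}^{2}=\frac{\sqrt3\pi}{2},\qquad \|Q'\|_{L^{2}}^{2}=\frac{\sqrt3\pi}{4},
\qquad E(Q)=0 .$$

When $\Ts<\infty$, scaling alone gives $\|u_{x}(t)\|_{L^{2}}\gtrsim(\Ts-t)^{-1/2}$.
Fraiman, \cite{fr}, and Landman, Papanicolaou, Sulem and Sulem, \cite{lpss}, predicted a
doubly logarithmic correction, and Perelman, \cite{pg}, constructed solutions that exhibit
it. Merle and Rapha\"el then developed a detailed theory for masses slightly above the
threshold, \cite{mr1,mr2,mr3}. We quote one of their results.

\begin{theorem}[\cite{mr3}]\label{tMR}
There is $\alpha>0$ such that if $u_{0}\in H^{1}$, $E(u_{0})<0$ and
$\|u_{0}\|_{L^{2}}^{2}<\|Q\|_{L^{2}}^{2}+\alpha$, then $\Ts<\infty$ and
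\begin{equation}\label{loglog}
\lim_{t\uparrow\Ts}\frac{\|u_{x}(t)\|_{L^{2}}}{\|Q'\|_{L^{2}}}
\Big(\frac{\Ts-t}{\log|\log(\Ts-t)|}\Big)^{1/2}=\frac1{\sqrt{2\pi}} .
\end{equation}
\end{theorem}

Their theory is perturbative around $Q$, and much less is known for large mass. Colliander
and Roudenko, \cite{cr}, observed that the Strichartz norm diverges at least
logarithmically. Recently Kwak and Kwon, \cite{kk}, excluded the self-similar rate for all
$L^{2}$ solutions in every dimension. For radial solutions in dimensions $d\geq2$ they
also proved a time-averaged log-log bound on the radius of the collapsing core.

A second feature of blow-up is mass concentration. In $H^{1}$ at least the mass of $Q$
concentrates, \cite{mt,hn}. This was carried below the energy space with the I-method, in
\cite{crsw} for $d=2$ and by Tzirakis, \cite{tz}, for \eqref{nls} with $s>10/11$. By
\cite{ke} and \cite{do} it holds in $L^{2}$. For $H^{1}$ data, L.~Zhang has just
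established the following description, conjectured in \cite{mr2}.

\begin{theorem}[{\cite[Theorem 1.2]{lz}}]\label{tZ}
Let $u_{0}\in H^{1}$ and $\Ts<\infty$. There are $u^{*}\in L^{2}$, distinct points
$x_{1},\dots,x_{J}$ with $J\geq1$, and numbers $M_{l}\geq\|Q\|_{L^{2}}^{2}$ such that, as
$t\uparrow\Ts$, $u(t)\rightharpoonup u^{*}$ in $L^{2}$ and
$$|u(t)|^{2}dx\to|u^{*}|^{2}dx+\sum_{l=1}^{J}M_{l}\,\delta_{x_{l}}$$
against bounded continuous functions.
\end{theorem}

These are lower bounds on the concentrated mass. Its exact value and the blow-up profile
are known under the small excess assumption of \cite{mr1,mr2}, and for specially
constructed solutions.

This leaves two natural questions. Can a large solution, using a profile other than $Q$,
collapse more slowly than \eqref{loglog}? And if a large solution obeys \eqref{loglog},
must it be a collapsing ground state? We answer both. To measure the speed in a way that
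makes sense for rough data we set
$$\cL(u)=\frac{8}{3\sqrt3}\,\liminf_{t\uparrow\Ts}\,
\frac{\int_{0}^{t}\int|u|^{6}dx\,dt'}{|\log(\Ts-t)|\,\log|\log(\Ts-t)|}.$$
Since $\int|u|^{6}=3\int|u_{x}|^{2}-6E$, the law \eqref{loglog} gives $\cL(u)=1$.

\begin{theorem}\label{tA}
Let $s>0$ and let $u_{0}\in H^{s}$ have arbitrary mass. If $\Ts<\infty$, then
$\cL(u)\geq1$.
\end{theorem}

\begin{theorem}\label{tB}
There is an absolute constant $c_{0}\in(0,1)$ such that every $H^{1}$ solution with
$\Ts<\infty$ satisfies, in the notation of Theorem \ref{tZ},
\begin{equation}\label{massrate}
\cL(u)\geq\sum_{l=1}^{J}\Big(1+c_{0}\min\big\{M_{l}-\|Q\|_{L^{2}}^{2},\,1\big\}\Big).
\end{equation}
If $\cL(u)=1$, then $J=1$, $M_{1}=\|Q\|_{L^{2}}^{2}$, and there are real functions $x(t)$,
$\gamma(t)$ such that, with $\lambda(t)=\|Q'\|_{L^{2}}/\|u_{x}(t)\|_{L^{2}}$,
\begin{equation}\label{resol}
\lim_{t\uparrow\Ts}\Big\|u(t)-u^{*}-\frac{e^{i\gamma(t)}}{\lambda(t)^{1/2}}\,
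Q\Big(\frac{\cdot-x(t)}{\lambda(t)}\Big)\Big\|_{L^{2}}=0 .
\end{equation}
\end{theorem}

\noindent{\bf Remark 1.} Theorem \ref{tA} is optimal by Theorem \ref{tMR}. Inequality
\eqref{massrate} bounds the singularity from above in terms of the rate. There are at most
$\cL(u)$ blow-up points, and $J$ separated bubbles obeying \eqref{loglog} give equality;
see \cite{fa} for log-log blow-up at several points. If $\cL(u)=J$, every atom has exactly
the mass of $Q$. If $\cL(u)<1+c_{0}$, there is one atom and its mass exceeds that of $Q$
by at most $(\cL(u)-1)/c_{0}$.

\medskip
\noindent{\bf Remark 2.} The proof uses no ansatz and no spectral property. Let $\Sigma$
be the elapsed time in the variable $-\log(\Ts-t)$. A virial estimate shows that on most
time windows the core exchanges only about $1/\Sigma$ of mass and momentum with its
exterior. Its tail is then dragged inwards down to the mass level $1/\Sigma$. Jensen's
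inequality turns this into a lower bound on the steepness of the tail, with the constant
of the formal tunneling computation (Proposition \ref{ptail}). The main step is a
monotonicity formula, Proposition \ref{pmono}, which carries this bound without loss from
the tail into the nonlinear core. The monotone quantity is constant for $Q$, and its
increments give the rigidity. Rough data are reduced to $H^{1}$ data by the I-method of
\cite{ckstt}. As in \cite{crsw,tz}, we use that the modified energy is negligible compared
with the modified kinetic energy.

\medskip
\noindent{\bf Remark 3.} The closest earlier work is \cite{kk}. In the radial case,
$d\geq2$, the coefficient $\sqrt{2\pi}$ already appears there, asymptotically in the far
tail of the core. Proposition \ref{ptail} is a nonradial 1d counterpart of that fact, with
a different proof. The sharp constant for a norm of the solution, and the rigidity, appear
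to be new. The mass coordinate was used for sharp inequalities by Benguria and Loss,
\cite{bl}. Virial weights built from the cumulative mass occur in \cite{pv} and, for the
critical gKdV equation up to the ground state mass, in \cite{zll}. Lemma \ref{lGN} is the
device of Ogawa and Tsutsumi, \cite{ot}, and the weight in Lemma \ref{lmove} is inspired
by Graf's construction in $N$-body scattering, \cite{gr}.

\medskip
\noindent{\bf Remark 4.} Our lower bound is an average in time, and we do not prove one
at every instant. We do not treat general $L^{2}$ data, and we do not determine the masses
$M_{l}$ when $\cL(u)>J$.

\medskip
We record two consequences. The second needs no regularity at all, and it includes a
scattering criterion.

\begin{corollary}\label{c1}
For every $H^{1}$ solution with $\Ts<\infty$, the upper limit of the quantity in
\eqref{loglog} is at least $1/\sqrt{2\pi}$. If it equals $1/\sqrt{2\pi}$, then
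\eqref{resol} holds.
\end{corollary}

\begin{corollary}\label{c2}
Let $u_{0},\,xu_{0}\in L^{2}$. If $\Ts<\infty$, then $\cL(u)\geq1$. If $\Ts=\infty$, then
either $u\in L^{6}([0,\infty)\times\R)$, so that $u$ scatters, or
$$\liminf_{t\to\infty}\frac{1}{\log t\,\log\log t}\int_{0}^{t}\!\!\int|u|^{6}dx\,dt'
\geq\frac{3\sqrt3}{8}.$$
\end{corollary}

We close with some notation. We write $A\lesssim B$ or $A=O(B)$ for $|A|\leq CB$. Implicit
constants may depend on the parameters fixed in the statement being proved, such as $s$,
$\ep$ and a bound $M$ on the mass. In a factor $1-C\ep$ the constant is absolute, and
$\ep>0$ is always small. Finally $a_{+}=\max\{a,0\}$.

\section{Linear and Virial Estimates}

We first recall the local theory, \cite{tc}. The Strichartz estimate
\begin{equation}\label{str}
\|v\|_{L_{t}^{\infty}L_{x}^{2}}+\|v\|_{L_{t,x}^{6}}\lesssim
\|v(t_{0})\|_{L^{2}}+\|iv_{t}+v_{xx}\|_{L_{t,x}^{6/5}}
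\end{equation}
shows that a solution continues, and keeps its Sobolev regularity, as long as its
$L^{6}_{t,x}$ norm is finite. If the mass is bounded and
$\|u_{x}(t_{0})\|_{L^{2}}\leq\Lambda$, the solution exists for a time
$\gtrsim\Lambda^{-2}$, during which $\|u_{x}\|_{L^{2}}\lesssim\Lambda$ and
$\|u\|_{L^{6}_{t,x}}\lesssim1$. Applying \eqref{str} to a difference of solutions, on
successive intervals where $\|u\|_{L^{6}_{t,x}}$ is small, gives the usual stability
statement.

\begin{lemma}\label{lstab}
Let $u$ be an $L^{2}$ solution on $[t_{0},t_{1}]$ and put $Z=1+\|u\|_{L_{t,x}^{6}}^{6}$.
If $d=\|v_{0}-u(t_{0})\|_{L^{2}}\leq e^{-CZ}$, the solution $v$ with $v(t_{0})=v_{0}$
exists on $[t_{0},t_{1}]$ and
$\|u-v\|_{L_{t}^{\infty}L_{x}^{2}\cap L_{t,x}^{6}}\leq de^{CZ}$. Here $C$ is absolute.
\end{lemma}

Let $\kappa=2/\sqrt3$. We use the normalized densities
$$\rho=\kappa|u|^{2},\qquad j=2\kappa\,{\rm Im}(\bar uu_{x}),\qquad k=4\kappa|u_{x}|^{2},$$
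which satisfy $k\rho=\rho_{x}^{2}+j^{2}$. \emph{From now on the mass of a set means the
integral of $\rho$ over it}, so that $Q$ has mass $\pi$. For $H^{1}$ solutions we have, in
the sense of distributions,
\begin{equation}\label{laws}
\rho_{t}+j_{x}=0,\qquad j_{t}+(k-\rho^{3}-\rho_{xx})_{x}=0,\qquad
\int(k-\rho^{3})\,dx=8\kappa E .
\end{equation}
Note that $\rho^{3}=\frac8{3\sqrt3}|u|^{6}$ is the integrand in $\cL$.

For an $H^{1}$ function we define
$$m(x)=\int_{-\infty}^{x}\rho,\qquad g(x)=\int_{-\infty}^{x}j,\qquad\psi=\rho+ig,$$
and $X(a)=\inf\{x:m(x)\geq a\}$. We have $|\psi_{x}|^{2}=k\rho$, and $k=0$ almost
everywhere on $\{\rho=0\}$. Hence $\psi$ can be viewed as an $H^{1}$ function of the
\emph{mass coordinate} $m$. It vanishes at $m=0$, and
\begin{equation}\label{coord}
k\,dx=|\psi_{m}|^{2}dm,\qquad\rho^{3}dx=\rho^{2}dm,\qquad dX\geq\frac{dm}{\rho}.
\end{equation}
For $Q$ one finds $\psi=2\sin m$, $0\leq m\leq\pi$. We need three inequalities at a fixed
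time.

\begin{lemma}\label{lGN}
Let $\Omega$ be an interval of mass at most $1/2$. Let $w\geq0$ be bounded, with $\sqrt w$
Lipschitz. If $\Omega$ is unbounded, or $w$ vanishes at one of its endpoints, then
$$\int_{\Omega}w\rho^{3}\leq\frac12\int_{\Omega}w\frac{\rho_{x}^{2}}{\rho}
+\frac12\int_{\Omega}|(\sqrt w)_{x}|^{2}\rho .$$
\end{lemma}
\begin{proof}
Integrate $(\sqrt w\rho)_{x}$ and use Cauchy-Schwarz. This bounds $\sup_{\Omega}w\rho^{2}$
by twice the right hand side. Now multiply by $\int_{\Omega}\rho\leq1/2$.
\end{proof}

\begin{lemma}\label{lconc}
Let $u\in H^{1}$ have mass at most $M$. If no interval of length $L$ has mass greater than
$\pi-\ep$, then $\int k\lesssim E(u)_{+}+L^{-2}$.
\end{lemma}
\begin{proof}
Let $c_{n}$ be a minimum point of $\rho$ on $[nL/2,(n+1)L/2]$. Then
$\sum\rho(c_{n})\leq2M/L$. In the mass coordinate $[c_{n},c_{n+1}]$ has length at most
$\pi-\ep$. On it subtract from $\rho$ the affine function of $m$ with the same boundary
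values, which does not increase $\|\rho_{m}\|_{L^{2}}$. Wirtinger's inequality gives there
$$\|\rho\|_{L^{2}(dm)}\leq(1-\ep/\pi)\|\rho_{m}\|_{L^{2}(dm)}
+\sqrt\pi\,(\rho(c_{n})+\rho(c_{n+1})).$$
Squaring and summing, $\int\rho^{3}dx\leq(1-\ep/\pi)\int k\,dx+O(L^{-2})$. We conclude
by \eqref{laws}.
\end{proof}

\begin{lemma}\label{lwirt}
Let $3/2\leq\mu\leq3$ and $\nu=\min\{\mu,\pi/2\}$. For real $f\in H^{1}(0,\mu)$ with
$f(0)=0$ we have $\Delta(f):=\int_{0}^{\mu}f_{m}^{2}-\int_{0}^{\nu}f^{2}\geq0$, and for an
absolute constant $C_{1}$,
$$\int_{0}^{\mu}f^{2}\leq C_{1}\Big(\Delta(f)+\frac16\int_{0}^{1/2}f^{2}\Big).$$
\end{lemma}
\begin{proof}
Extending $f$ by a constant reduces the claim to $\mu=3$. By Wirtinger's inequality on
$(0,\pi/2)$, the form $\Delta$ is then nonnegative and vanishes only on multiples of
$\sin\min\{m,\pi/2\}$. So the form in parentheses is positive definite, and the bound
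follows from the compactness of $H^{1}(0,3)\subset L^{2}(0,3)$.
\end{proof}

The last lemma of this section says that mass travels a distance $O(\sqrt h)$ in time $h$,
however large the gradient is. Fix a smooth nondecreasing $\varphi$ which equals $0$ on
$(-\infty,0]$ and $1$ on $[1,\infty)$.

\begin{lemma}\label{lmove}
Let $u$ be an $H^{1}$ solution on $[T-L^{2},T]$ with mass at most $M$ and $L^{2}E\leq1$.
Let $x_{0}\in\R$ and $F(t)=\int\varphi(\frac{x-x_{0}}L)\rho(t,x)dx$. Then
$$|F(T)-F(T-h)|\lesssim\sqrt h/L,\qquad0<h\leq L^{2},$$
with a constant that depends only on $M$.
\end{lemma}
\begin{proof}
Let $0<r\leq L$ and $f=\pm cL^{2}\varphi(\frac{x-x_{0}}L)$, with $c$ so small that
$|f''|\leq1$ and $|f'''|\leq1/r$. Put $B=x^{2}-f$, so that $1\leq B''\leq3$. Let $\ell_{y}$
be the tangent line to $B$ at $y$; thus $\partial_{y}\ell_{y}(x)=B''(y)(x-y)$. Set
$$B_{z}=\max\{\ell_{y}:y\in z+r{\bf Z}\}.$$
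Then $|B-B_{z}|\lesssim r^{2}$. Between consecutive nodes $y$ and $y+r$ the function
$B_{z}$ has one corner, at the barycenter of $B''$ on $[y,y+r]$. The corner is at distance
at least $r/6$ from both nodes, and the slope jumps there by at most $3r$.

Let $\delta\leq1/100$. Let $\eta$ be an even mollifier at scale $\delta r$, supported in
$[-\delta r,\delta r]$ and with a smooth square root. Define
$$V_{z}(t)=\int(x^{2}-B_{z}*\eta)\rho\,dx,\qquad W(t)=\min_{z}V_{z}(t).$$
The minimum exists by periodicity in $z$, and $W=\int f\rho\,dx+O(r^{2})$.

Fix a time and a minimizing $z$. We claim that little mass lies near the corners. Let
$d=12\delta r$ and $H=B_{z+d}+B_{z-d}-2B_{z}$. Since
$|\partial_{y}^{2}\ell_{y}(x)|\leq5$ for $|x-y|\leq2r$, we have $H\geq-5d^{2}$ everywhere.
Within $2\delta r$ of the corner in $[y,y+r]$,
$$H\geq\ell_{y+d}+\ell_{y+r-d}-2\max\{\ell_{y},\ell_{y+r}\}
\geq d(r-2d)-6\delta r^{2}\geq3\delta r^{2}.$$
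Minimality gives $\int(H*\eta)\rho\,dx\leq0$. Therefore the $\delta r$-neighborhood of the
corners has mass at most $240\,\delta M$. We fix $\delta$ so that this is at most $1/2$.

The function $w=(B_{z}*\eta)''\geq0$ is a sum of disjoint bumps supported in this
neighborhood. By \eqref{laws} and Lemma \ref{lGN}, at the time in question
$$V_{z}''=16\kappa E-\int w(k-\rho^{3})\,dx+\int w_{xx}\rho\,dx<Cr^{-2},$$
with $C=C(M)$. So at each time the continuous function $W-Cr^{-2}t^{2}/2$ is touched from
above by a $C^{2}$ function with negative second derivative. It is therefore concave.
Taking $r=\sqrt h$ and both signs in $f$, we get
$$|F(T)-2F(T-h)+F(T-2h)|\lesssim h/L^{2},\qquad2h\leq L^{2}.$$
Thus $e(h)=|F(T)-F(T-h)|$ satisfies $e(h)\leq\frac12e(2h)+O(h/L^{2})$ and $e\leq M$.
Iteration gives $e(h)\lesssim hL^{-2}\log(2L^{2}/h)\lesssim\sqrt h/L$.
\end{proof}

We use the lemma in the following form. Write $\varrho_{t}=\rho(t)dx$ and $r=\sqrt{T-t}$.
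There is $R_{1}=R_{1}(M,\ep)\geq1$ such that, whenever the lemma applies with $L=R_{1}r$,
every interval $\Omega$ and its open $R_{1}r$-neighborhood $\Omega^{+}$ satisfy
\begin{equation}\label{move}
\varrho_{t}(\Omega)\leq\varrho_{T}(\Omega^{+})+\ep,\qquad
\varrho_{T}(\Omega)\leq\varrho_{t}(\Omega^{+})+\ep .
\end{equation}
Indeed, a difference of two of the steps in the lemma lies between the indicator functions
of $\Omega$ and $\Omega^{+}$. For a half-line one step and the conservation of mass
suffice. Passing to the limit in the lemma, \eqref{move} also holds for $T=\Ts$ and small
$r$, where $\varrho_{\Ts}$ is $\kappa$ times the measure in Theorem \ref{tZ}.

\section{The I-method, the monotonicity formula and the proof of
Theorems \ref{tA} and \ref{tB}}

For $0<s<1$ let $I=I_{N}$ be the operator of \cite{ckstt}. Its symbol
$\theta(\xi)=\theta_{1}(\xi/N)$ is smooth, even and nonincreasing in $|\xi|$. It equals
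$1$ for $|\xi|\leq N$ and $(|\xi|/N)^{s-1}$ for $|\xi|\geq2N$. We count time steps with the
Strichartz norm, so any power gain in the almost conservation law will do. This is why
every $s>0$ is allowed.

\begin{proposition}\label{pI}
There is $\eta=\eta(s)>0$ with the following property. Let $u$ be an $H^{s}$ solution on
$[t_{0},t_{1}]$ with mass at most $M$, $\|u\|_{L_{t,x}^{6}}\leq\eta$ and
$\|\partial_{x}Iu(t_{0})\|_{L^{2}}\leq\Lambda\leq N$. Then
$$|E(Iu(t_{1}))-E(Iu(t_{0}))|\lesssim\Lambda^{2}(\Lambda/N)^{1/2}.$$
\end{proposition}
\begin{proof}
By scaling and density we take $\Lambda=1$ and $u$ smooth. Let $P_{K}$, $K=1,2,4,\dots$,
be inhomogeneous Littlewood-Paley projections, and put
$\|f\|_{B_{p}}^{2}=\sum_{K}K^{2}\|P_{K}f\|_{L_{t,x}^{p}}^{2}$. In
$P_{K}(f_{1}\cdots f_{5})$ some factor has frequency $K'\gtrsim K$, and then
$K\theta(K)\lesssim(K/K')^{s}K'\theta(K')$. H\"older's inequality and Schur's test give
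\begin{equation}\label{prod}
\|I(f_{1}\cdots f_{5})\|_{B_{6/5}}\lesssim
\sum_{n}\|If_{n}\|_{B_{6}}\prod_{n'\neq n}\|f_{n'}\|_{L_{t,x}^{6}},
\end{equation}
and the same holds with $I$ replaced by the identity. For small $\eta$, \eqref{str} and
\eqref{prod} yield $\|Iu\|_{B_{6}}+\|Iu\|_{L_{t}^{\infty}H_{x}^{1}}\lesssim1$. In
particular we may assume that $N$ is large.

Let $G=|Iu|^{4}Iu-I(|u|^{4}u)$. Differentiating the energy, its increment is at most
$$\Big|\iint(Iu_{xx}+|Iu|^{4}Iu)\,\bar G\,dx\,dt\Big|\lesssim\|G\|_{B_{6/5}}.$$
Split $u=u_{lo}+u_{hi}$ at frequency $\sqrt N$. Then $Iu_{lo}=u_{lo}$ and
$\|u_{hi}\|_{L_{t,x}^{6}}\lesssim N^{-1/2}$. In the expansion of $G$ the terms without
$u_{hi}$ cancel. Those with at least two high factors are $O(N^{-1/2})$ by \eqref{prod}.
The others are, up to conjugation, commutators $[I,a]u_{hi}$, where $a$ is a product of
four low factors. By Bernstein's inequality
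$\|a_{x}\|_{L_{t,x}^{3/2}}\lesssim\sqrt N$. The function $[I,a]P_{K}u_{hi}$ vanishes for
$K\leq N/10$. For larger $K$ it has frequency comparable to $K$, where the kernel of $I$
has first moment $O(\theta(K)/K)$. Hence
$$\|[I,a]u_{hi}\|_{B_{6/5}}^{2}\lesssim
N\sum_{K>N/10}\theta(K)^{2}\|P_{K}u\|_{L_{t,x}^{6}}^{2}\lesssim N^{-1}.\qedhere$$
\end{proof}

The heart of the paper is the next proposition. We first derive the theorems from it and
prove it at the end.

\begin{proposition}\label{pkey}
Given $M$, $R_{0}\geq1$ and a small $\ep$, the following holds for all large $\Sigma$. Let
$u$ be an $H^{1}$ solution on $[T-1,T-e^{-\Sigma}]$ with mass at most $M$ and $E\leq1$.
Let $Y$ be a finite set with mutual distances at least $1$. Let $x_{1},\dots,x_{J}\in Y$
be distinct and let $\mu_{1},\dots,\mu_{J}\geq\pi-\ep$. Suppose that at every time, with
$r=\sqrt{T-t}$,

{\rm(a)} each component of $\{x:\dist(x,Y)>R_{0}r\}$ has mass at most $1/2$;

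{\rm(b)} each interval $\{|x-x_{l}|\leq R_{0}r\}$ has mass at least $\mu_{l}$.

\noindent Then, for an absolute constant $c_{0}\in(0,1)$,
$$\int_{T-1}^{T-e^{-\Sigma}}\!\!\!\int\rho^{3}dx\,dt\geq(1-C\ep)\,\Sigma\log\Sigma\,
\sum_{l=1}^{J}\big(1+c_{0}\min\{(\mu_{l}-\pi)_{+},1\}\big).$$
\end{proposition}

It gives a uniform lower bound for the cost of focusing by a large factor.

\begin{proposition}\label{pcost}
Given $M$ and a small $\ep$, the following holds for all large $\Sigma$. Let $u$ be an
$H^{1}$ solution on $[t_{0},T]$ with mass at most $M$ and
$\|u_{x}(t_{0})\|_{L^{2}}\leq1$. Suppose that at time $T$ some interval of length
$e^{-\Sigma/2}$ has mass at least $\pi-\ep$. Then
$$\int_{t_{0}}^{T}\!\!\int\rho^{3}dx\,dt\geq(1-C\ep)\,\Sigma\log\Sigma .$$
\end{proposition}
\begin{proof}
We have $E\leq1$ and $\|u_{x}(T)\|_{L^{2}}\gtrsim e^{\Sigma/2}$. By the local theory
$T-t_{0}\gtrsim1$. So \eqref{move} holds at the time $T-e^{-\sigma}$ for all $\sigma$
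larger than some $\sigma_{1}(M,\ep)\geq0$.

Let $x_{1}$ be the center of the given interval. Choose a set $Y_{0}\ni x_{1}$ of at most
$4M+2$ points such that each component of its complement has mass at most $1/4$ at time
$T$. Remove from $[\sigma_{1},\Sigma]$ all $\sigma$ for which
$|\sigma+2\log|y-y'||<2$ for some distinct $y,y'\in Y_{0}$. What remains is a union of
$O(1)$ intervals. Those of length at least $\Sigma^{1-\ep}$ have total length
$\Sigma-O(\Sigma^{1-\ep})$.

Let $[\sigma',\sigma'']$ be one of them. Every distance in $Y_{0}$ is either at most
$e^{-1-\sigma''/2}$ or at least $e^{1-\sigma'/2}$, so the first alternative defines an
equivalence relation. Let $Y\ni x_{1}$ be a set of representatives. By \eqref{move},
conditions (a) and (b) hold for $\sigma\in[\sigma',\sigma'']$ with $R_{0}=R_{1}+1$, $J=1$
and $\mu_{1}=\pi-2\ep$. After dilating space by $e^{\sigma'/2}$ we can apply Proposition
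\ref{pkey}. This interval contributes at least $(1-C\ep)(\sigma''-\sigma')\log\Sigma$, and
we add up.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{tA}}]
We may take $s<1$. Fix $\ep$, let $t_{*}$ be close to $\Ts$ and put
$S=|\log(\Ts-t_{*})|$. We show that $\int_{0}^{t_{*}}\!\int\rho^{3}\geq(1-C\ep)S\log S$.
We may assume that this integral is at most $S\log S$. Let $\Sigma=S^{1-\ep}$. For the
integers $n$ with $\ep S\leq n\Sigma\leq(1-\ep)S$ set
$$r_{n}=e^{-n\Sigma/2},\qquad N_{n}=r_{n}^{-1-s/2}.$$
Let $t_{n}$ be the largest $t\leq t_{*}$ such that, throughout $[0,t]$, no interval of
length $r_{n}$ has mass greater than $\pi-\ep$. For large $S$ it is well defined, and
$t_{n}\leq t_{n+1}$.

We claim that, with $I=I_{N_{n}}$ and $C_{*}=C_{*}(M,\ep)$,
\begin{equation}\label{boot}
\|\partial_{x}Iu(t)\|_{L^{2}}\leq C_{*}/r_{n},\qquad
\|u(t)-Iu(t)\|_{L^{2}}\lesssim r_{n}^{s/2},\qquad0\leq t\leq t_{n}.
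\end{equation}
Initially $\|\partial_{x}Iu_{0}\|_{L^{2}}^{2}\lesssim N_{n}^{2-2s}\leq r_{n}^{s-2}$.
Suppose that the first bound holds on $[0,t]$ with $2C_{*}$ in place of $C_{*}$. The
second then follows, because $|\xi|\theta(\xi)\gtrsim N_{n}$ for $|\xi|\geq N_{n}$. Thus no
interval of length $r_{n}$ carries more than $\pi-\ep/2$ of the mass of $Iu(t)$. We apply
Proposition \ref{pI} on $O(S\log S)$ intervals. Since $r_{n}\leq e^{-\ep S/2}$,
$$E(Iu(t))\leq O\big(r_{n}^{s-2}+r_{n}^{s/4-2}S\log S\big)\leq r_{n}^{-2}.$$
Lemma \ref{lconc} now gives the first bound, with a constant that we take as $C_{*}$. By
continuity \eqref{boot} follows.

Next, $t_{n}<t_{*}$. Otherwise the solution with data $Iu(t_{*})$ would exist for a time
$\gtrsim r_{n}^{2}$ with bounded $L^{6}_{t,x}$ norm. By \eqref{boot} and Lemma \ref{lstab}
so would $u$. This is impossible, as $r_{n}^{2}\geq e^{\ep S}(\Ts-t_{*})$. Consequently,
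at time $t_{n}$ some interval of length $r_{n}$ has mass $\pi-\ep$.

Finally we show that $\int_{t_{n}}^{t_{n+1}}\!\int\rho^{3}\geq(1-C\ep)\Sigma\log\Sigma$.
We may assume that the integral is at most $\Sigma\log\Sigma=o(S)$. Let $v$ be the $H^{1}$
solution with $v(t_{n})=I_{N_{n}}u(t_{n})$. By \eqref{boot} and Lemma \ref{lstab}, $v$
exists on $[t_{n},t_{n+1}]$ and
$$\|u-v\|_{L_{t}^{\infty}L_{x}^{2}\cap L_{t,x}^{6}}\lesssim e^{-s\ep S/4+o(S)}.$$
Dilate space by $C_{*}/r_{n}$. Then $v$ starts with $\|v_{x}\|_{L^{2}}\leq1$, and ends
with mass at least $\pi-2\ep$ in an interval of length $C_{*}e^{-\Sigma/2}$. Proposition
\ref{pcost} gives the desired bound for $v$, hence for $u$. There are at least
$(1-3\ep)S/\Sigma$ intervals $[t_{n},t_{n+1}]$, and $\log\Sigma=(1-\ep)\log S$. Summing
over them proves the theorem.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{tB}}]
Choose a finite set $Y\supset\{x_{1},\dots,x_{J}\}$ such that each component of its
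complement has $\varrho_{\Ts}$-measure at most $1/4$. By \eqref{move}, conditions (a) and
(b) hold on some interval $[t_{0},\Ts)$, with $R_{0}=R_{1}$ and $\mu_{l}=\kappa M_{l}-\ep$.
Take $t_{0}$ close to $\Ts$ and rescale so that $\Ts-t_{0}=1$. Then $E\leq1$ and the
distances in $Y$ are at least $1$. We apply Proposition \ref{pkey}, let $\Sigma\to\infty$
and then $\ep\to0$. Since $\kappa M_{l}-\pi\geq M_{l}-\|Q\|_{L^{2}}^{2}$, we obtain
\eqref{massrate}.

Now let $\cL(u)=1$. Then $J=1$ and $M_{1}=\|Q\|_{L^{2}}^{2}$, and the rest is the classical
variational argument. It is enough to obtain \eqref{resol} along a subsequence of any
sequence $t_{n}\uparrow\Ts$. Let $\lambda_{n}=\lambda(t_{n})\to0$ and
$v_{n}=\lambda_{n}^{1/2}u(t_{n},\lambda_{n}\cdot+y_{n})$, with $y_{n}$ to be chosen. Then
$\|v_{n}'\|_{L^{2}}=\|Q'\|_{L^{2}}$ and $E(v_{n})\to0$.

By Lemma \ref{lconc}, for each $\ep$ some interval of bounded length carries at least
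$\pi-\ep$ of the mass of $v_{n}$. By Theorem \ref{tZ}, the union of any two intervals of
bounded length carries at most $\pi+o(1)$. So the intervals for different $\ep$ meet, and
we choose $y_{n}$ so that they stay bounded. Along a subsequence
$v_{n}\rightharpoonup V$ in $H^{1}$. The same two facts show that $V$ has mass $\pi$, and
that the mass of $v_{n}-V$ on unit intervals tends to zero uniformly. Hence $v_{n}\to V$
in $L^{\infty}$ and in $L^{6}$. Therefore
$$\|V\|_{L^{2}}=\|Q\|_{L^{2}},\qquad
\|V\|_{L^{6}}^{6}=3\|Q'\|_{L^{2}}^{2}\geq3\|V'\|_{L^{2}}^{2}.$$
At this mass the sharp Gagliardo-Nirenberg inequality reads
$\|V\|_{L^{6}}^{6}\leq3\|V'\|_{L^{2}}^{2}$, with equality only for $Q$ up to phase,
translation and scaling, \cite{mw,tc}. Thus $V=e^{i\gamma}Q(\cdot-y)$.

Put $V_{n}=\lambda_{n}^{-1/2}V((\cdot-y_{n})/\lambda_{n})$. Then $V_{n}\rightharpoonup0$,
$u(t_{n})\rightharpoonup u^{*}$ and $\int u(t_{n})\bar V_{n}\to\|Q\|_{L^{2}}^{2}$. By
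Theorem \ref{tZ},
$$\|u(t_{n})-u^{*}-V_{n}\|_{L^{2}}^{2}\to
\|u_{0}\|_{L^{2}}^{2}-\|u^{*}\|_{L^{2}}^{2}-\|Q\|_{L^{2}}^{2}=0 .\qedhere$$
\end{proof}

\begin{proof}[Proof of the corollaries]
If the upper limit in Corollary \ref{c1} is $a/\sqrt{2\pi}$, energy conservation gives
$\cL(u)\leq a^{2}$, and Theorem \ref{tB} applies.

In Corollary \ref{c2}, the operator $x+2it\partial_{x}$ commutes with the linear equation
and acts on $|u|^{4}u$ like a derivative. So \eqref{str} gives
$(x+2it\partial_{x})u\in C([0,\Ts);L^{2})$. The pseudoconformal transform
$$v(t,x)=|t|^{-1/2}e^{ix^{2}/4t}u(-1/t,-x/t),\qquad t<-1/\Ts,$$
is then an $H^{1}$ solution, where $1/\infty=0$. The transform preserves the $L^{6}_{t,x}$
norm. If this norm is infinite, $v$ blows up at the finite time $-1/\Ts$. We apply Theorem
\ref{tA} to $v$ and change variables back.
\end{proof}

It remains to prove Proposition \ref{pkey}, whose hypotheses are in force from now on. We
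write
$$\tau=T-t=e^{-\sigma},\qquad r=\sqrt\tau,\qquad R=\Sigma^{\ep},$$
so that $dt=\tau\,d\sigma$, and we take $\Sigma$ large. We may assume that
\begin{equation}\label{apriori}
\iint k\,dx\,dt\leq R\Sigma,
\end{equation}
since otherwise the conclusion follows from \eqref{laws}. We use only
$\sigma\geq\ep\Sigma$, where $8Rr<1$. Put
$$z=\frac{\dist(x,Y)}{Rr},\qquad
\cE(\sigma)=\int_{3/2\leq z\leq7/2}(\tau k+\rho)\,dx .$$
The quantity $\cE$ controls what the cores exchange with their exterior. The first step
shows that it is small most of the time.

\begin{proposition}\label{pext}
We have $\int_{2\ep\Sigma}^{(1-\ep)\Sigma}\cE\,d\sigma\lesssim R^{2}$.
\end{proposition}
\begin{proof}
Fix an integer $n\geq1/\ep$ and let $\omega(z)=((z-1)(4-z))_{+}$. Let $\vartheta$ increase
from $0$ on $z\leq1$ to $1$ on $z\geq4$, with $\vartheta'$ a constant multiple of
$\omega^{n}$. Let $\Theta(0)=0$ and $\Theta'=z^{2}\vartheta'/2$. With $\xi=x-y$, where $y$
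is the nearest point of $Y$, define
$$D=\int\big((1-\vartheta(z))\,\xi j-R^{2}\Theta(z)\rho\big)dx .$$
Set $\alpha=\xi/2\tau$ and
$\tilde k=k+2\alpha j+\alpha^{2}\rho=(\rho_{x}^{2}+(j+\alpha\rho)^{2})/\rho$. Using
$z_{t}=z/2\tau$, $\xi z_{x}=z$ and \eqref{laws}, we find
$$\frac{dD}{dt}=8\kappa E-\int\vartheta(k-\rho^{3})-\int z\vartheta'(\tilde k-\rho^{3})
+\frac1{R^{2}\tau}\int(z\vartheta)'''\rho .$$
By (a) we can apply Lemma \ref{lGN} with the weights $\vartheta$ and $z\vartheta'$.
Moreover
$$|(z\vartheta)'''|+|(\sqrt\vartheta)'|^{2}+|(\sqrt{z\vartheta'})'|^{2}
\lesssim\omega^{n-2},\qquad\min\{\vartheta,z\vartheta'\}\gtrsim\omega^{n+1},$$
and $2(k+\tilde k)\geq\alpha^{2}\rho\geq R^{2}\rho/4\tau$ for $z\geq1$. Hence, with
constants depending on $n$,
$$\frac{dD}{d\sigma}\leq8\kappa\tau-c\int\omega^{n+1}(\tau k+R^{2}\rho)
+CR^{-2}\int\omega^{n-2}\rho .$$
Half of the negative term absorbs the last one, except where $\omega\lesssim R^{-4/3}$.
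That region contributes $O(R^{-n})=O(1/\Sigma)$. So
$$\frac{dD}{d\sigma}\leq8\kappa\tau+O(1/\Sigma)-c'\cE .$$
We have $|D|\lesssim R^{2}+R(\tau\int k)^{1/2}$. By \eqref{apriori}, each of the intervals
$[\ep\Sigma,2\ep\Sigma]$ and $[(1-\ep)\Sigma,\Sigma]$ contains a point at which
$\tau\int k\leq R/\ep$. We integrate between these two points.
\end{proof}

Let
$$\delta=R^{5}/\Sigma,\qquad m_{0}=R^{2}\delta=\Sigma^{7\ep-1}.$$
We consider windows $[\sigma_{0},\sigma_{0}+R^{2}]\subset[2\ep\Sigma,(1-\ep)\Sigma]$, and
call a window \emph{quiet} if the integral of $\cE$ over it is at most $\delta$. By
Proposition \ref{pext} and Chebyshev's inequality, the $\sigma_{0}$ for which this fails
have measure $O(\Sigma/R)$. So the $\sigma_{0}$ that give quiet windows have measure at
least $(1-4\ep)\Sigma$. On a window we use the average
$$\av F=\frac2{R^{2}}\int_{\sigma_{0}}^{\sigma_{0}+R^{2}}F(\sigma)\,
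\sin^{2}\Big(\frac{\pi(\sigma-\sigma_{0})}{R^{2}}\Big)d\sigma .$$
Integration by parts and Cauchy-Schwarz give
\begin{equation}\label{parts}
|\av{\partial_{\sigma}F}|\lesssim R^{-2}\av{F^{2}}^{1/2}.
\end{equation}
Our goal is to show that on each quiet window
\begin{equation}\label{window}
\Big\langle\tau\int\rho^{3}dx\Big\rangle\geq(1-C\ep)\log\Sigma\,
\sum_{l=1}^{J}\big(1+c_{0}\min\{(\mu_{l}-\pi)_{+},1\}\big).
\end{equation}
By \eqref{laws} we may assume that $\av{\tau\int k\,dx}\leq R$.

We fix such a window and one of the points $x_{l}$, which we move to the origin. We study
the left half of its core. Let $\chi$ be a fixed smooth cutoff in the variable $x/Rr$,
with values in $[0,1]$, equal to $0$ for $x\leq-3Rr$ and to $1$ for $x\geq-2Rr$. \emph{The
letters $\rho,j,k,m,g,\psi,X$ now refer to $\chi u$}, and the densities of $u$ carry a
subscript $u$. Put
$$\mu=\tfrac12\min\{\mu_{l},\pi+1\}.$$
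By (b),
\begin{equation}\label{range}
-3Rr\leq X(t,a)\leq R_{0}r,\qquad0<a\leq\mu .
\end{equation}
Let $h=\chi^{2}$. Then $\rho=h\rho_{u}$, $j=hj_{u}$ and
$k=hk_{u}+4\chi_{x}^{2}\rho_{u}+2h_{x}\partial_{x}\rho_{u}$. From \eqref{laws} we get, at
fixed $x$,
\begin{equation}\label{forced}
m_{t}=-j+p,\qquad g_{t}=-(k-\rho^{3}-\rho_{xx})+q,
\end{equation}
where
\begin{align*}
p&=\int_{-\infty}^{x}(h_{t}\rho_{u}+h_{x}j_{u}),\\
q&=k-hk_{u}+(h-h^{3})\rho_{u}^{3}-h_{xx}\rho_{u}-3h_{x}\partial_{x}\rho_{u}\\
&\qquad+\int_{-\infty}^{x}\big(h_{t}j_{u}+h_{x}(k_{u}-\rho_{u}^{3})
+h_{xx}\partial_{x}\rho_{u}\big).
\end{align*}

\begin{lemma}\label{lsource}
The functions $p$ and $q$ vanish for $x\leq-3Rr$, and
$$\av{\tau^{2}\|p\|_{L^{\infty}}^{2}}^{1/2}\lesssim\delta,\qquad
\Big\langle\tau\int_{-3Rr}^{Rr}|q|\,dx\Big\rangle\lesssim R\delta .$$
\end{lemma}
\begin{proof}
Let $\zeta(z)$ be a smooth cutoff equal to $1$ on $[2,3]$ and supported in $[3/2,7/2]$.
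Both $\int\zeta\rho_{u}dx$ and, by \eqref{laws}, its $\sigma$-derivative are $O(\cE)$. So
the layer $\{2\leq z\leq3\}$ has mass $O(\delta)$ throughout the window. Lemma \ref{lGN}
with $w=\zeta^{2}$ shows that the integral of $\tau\rho_{u}^{3}$ over the layer is
$O(\cE)$. The local terms of $q$, and the two integrands above, are supported in this
layer. Finally $|h_{t}|+|h_{xx}|+\chi_{x}^{2}\lesssim1/\tau$ and
$|j_{u}|,|\partial_{x}\rho_{u}|\leq(k_{u}\rho_{u})^{1/2}$. Therefore
$\tau|p|\lesssim(\delta\cE)^{1/2}$ and $\tau\int_{-3Rr}^{Rr}|q|\,dx\lesssim R\cE$. We
conclude since $\av\cE\leq\delta$.
\end{proof}

We now compare $\psi$ with the ground state. For $0<m\leq\mu$ let
$$b(t,m)=\frac{\psi(t,m)}{\sin m},\qquad\cN(m)=\av{\tau|b(\cdot,m)|^{2}},\qquad
\cK=\int_{0}^{\mu}\av{\tau|\psi_{m}|^{2}}\,dm .$$
These averages are taken at fixed $m$. By \eqref{coord} and the formula for $k$, we have
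$\cK\leq R+O(\delta)$. The next proposition is the monotonicity formula: up to a bounded
error, $\cN$ increases from the tail towards the center.

\begin{proposition}\label{pmono}
Let $m_{0}\leq m_{1}<m_{2}\leq\mu$. Let $\beta(m)=\cot\max\{m,m_{1}\}-\cot m_{2}$ for
$m\leq m_{2}$, and $\beta=0$ for $m\geq m_{2}$. Then
$$\cN(m_{2})-\cN(m_{1})=2\int_{0}^{m_{2}}\beta\,
\big\langle\tau(\sin^{2}m\,|b_{m}|^{2}+g^{2})\big\rangle\,dm+O(1).$$
\end{proposition}
\begin{proof}
Let first $\beta$ be any smooth function that vanishes for $m\geq\mu$. Locally in $x$ we
have $\beta(m)\in C_{t}H^{1}\cap C_{t}^{1}L^{2}$ and
$g\in C_{t}H^{1}\cap C_{t}^{1}H^{-1}$, and their product has compact support in $x$. So we
may differentiate its integral using \eqref{forced}. We integrate the term
$\beta(m)\rho_{xx}$ by parts and use \eqref{coord}. This gives
$$\frac d{dt}\int\beta(m)g\,dx=-\int\big(\beta(|\psi_{m}|^{2}-\rho^{2})
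+\beta'\,{\rm Re}(\bar\psi\psi_{m})\big)dm+\int(\beta'pg+\beta q)\,dx .$$
Now $\rho^{2}=|\psi|^{2}-g^{2}$, and
\begin{align*}
|\psi_{m}|^{2}-|\psi|^{2}&=\sin^{2}m\,|b_{m}|^{2}+(\sin m\cos m\,|b|^{2})_{m},\\
{\rm Re}(\bar\psi\psi_{m})&=\sin m\cos m\,|b|^{2}+\tfrac12\sin^{2}m\,(|b|^{2})_{m}.
\end{align*}
The terms with $\sin m\cos m$ combine into the derivative of $\beta|\psi|^{2}\cot m$. This
function tends to zero as $m\to0$, because
$|\psi(m)|^{2}\leq m\int_{0}^{m}|\psi_{m}|^{2}$. Hence
\begin{align}\label{ident}\begin{split}
\frac d{dt}\int\beta g\,dx=&-\frac12\int\beta'\sin^{2}m\,(|b|^{2})_{m}\,dm
-\int\beta(\sin^{2}m\,|b_{m}|^{2}+g^{2})\,dm\\
&+\int(\beta'pg+\beta q)\,dx .
\end{split}\end{align}

The $\beta$ of the statement has $\beta'\sin^{2}m=-1$ on $(m_{1},m_{2})$ and $\beta'=0$
elsewhere. It satisfies $0\leq\beta\lesssim(m+m_{0})^{-1}$ and
$|\beta'|\lesssim(m+m_{0})^{-2}$. We apply \eqref{ident} to smooth approximations with the
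same bounds. Let
$$\Phi(\sigma)=\sup_{0<m\leq\mu}\frac{r|\psi|}{m+m_{0}},$$
a bounded function on the window. By \eqref{range},
$$\Big|\int\beta g\,dx\Big|\lesssim R\Phi,\qquad
\Big|\int(\beta'pg+\beta q)dx\Big|\lesssim
\frac1{m_{0}}\Big(R\Phi\|p\|_{L^{\infty}}+\int_{-3Rr}^{Rr}|q|\,dx\Big).$$
We multiply \eqref{ident} by $2\tau$, average, and use \eqref{parts}, Lemma \ref{lsource}
and $m_{0}=R^{2}\delta$. In the limit we obtain the stated identity with the error
\begin{equation}\label{err}
O\big(R^{-1}(1+\av{\Phi^{2}}^{1/2})\big).
\end{equation}

It remains to bound $\Phi$. Let
$$\mathcal D=\tau\int_{0}^{1/2}\frac{\sin^{2}m\,|b_{m}|^{2}}{m+m_{0}}\,dm .$$
For $m\leq1/2$, Cauchy-Schwarz gives
$\tau|b(m)-b(1/2)|^{2}\lesssim(\log\frac1m+\frac{m_{0}}m)\mathcal D$. Also
$|\psi|^{2}\lesssim\int_{0}^{\mu}|\psi_{m}|^{2}$ on $[0,\mu]$. These two bounds imply
$$\av{\Phi^{2}}\lesssim\cK+\av{\mathcal D}\log\Sigma .$$
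On the other hand, the identity with $m_{1}=m_{0}$ and $m_{2}=1$, together with
$\cN(1)\lesssim\cK$, gives
$$\av{\mathcal D}\lesssim\cK+R^{-1}(1+\av{\Phi^{2}}^{1/2}).$$
Since $\cK\lesssim R$, we get $\av{\Phi^{2}}\lesssim R\log\Sigma$. So \eqref{err} is
$O(1)$.
\end{proof}

The starting value for this monotonicity comes from the tail. The argument uses only the
transport of mass.

\begin{proposition}\label{ptail}
As $\Sigma\to\infty$,
$$\max_{m_{0}\leq m\leq1/R}\cN(m)\geq(1-8\ep-o(1))\,\frac2\pi\log\Sigma .$$
\end{proposition}
\begin{proof}
Define the mean self-similar position of the label $m$, measured to the left, and its
average over the outer labels:
$$y(m)=-\av{X(\cdot,m)/r},\qquad\bar y(m)=\frac1m\int_{0}^{m}y .$$
The function $y$ is nonincreasing, so $y\leq\bar y$. By \eqref{range}, $y\geq-R_{0}$. By
\eqref{coord} and Jensen's inequality, for almost every $m$,
\begin{equation}\label{slope}
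-y'(m)\geq\av{1/(r\rho)}\geq\av{\tau\rho^{2}}^{-1/2}.
\end{equation}

Let $G(t,a)=\int_{0}^{a}X(t,m)\,dm$. For any fixed $x_{0}\geq X(t,a)$ we have
$$G(t,a)=ax_{0}-\int_{-\infty}^{x_{0}}\min\{m(t,x),a\}\,dx .$$
Thus \eqref{forced} gives $G_{t}=g(t,a)-\int_{\{m(t,x)<a\}}p\,dx$ for almost every $t$,
where $g$ is read in the mass coordinate. By \eqref{range} it follows that
$$\partial_{\sigma}\frac Gr=\frac G{2r}+rg+O(R\tau\|p\|_{L^{\infty}}),\qquad
\Big|\frac Gr\Big|\leq3Ra .$$
We average, using \eqref{parts} and Lemma \ref{lsource}. For $m_{0}\leq m\leq\mu$ this
gives
\begin{equation}\label{speed}
\frac{|\bar y(m)|}2\leq\frac{\av{\tau g^{2}}^{1/2}}m+O(1/R).
\end{equation}

Let $\sqrt K=1+\max\sqrt{\cN}$, with the maximum over $[m_{0},1/R]$. Since
$\av{\tau(\rho^{2}+g^{2})}\leq m^{2}\cN(m)$ and $y_{+}\leq|\bar y|$, inequality
\eqref{speed} shows that on this interval
$$\frac{\av{\tau\rho^{2}}}{m^{2}}+\frac{y_{+}^{2}}4\leq K .$$
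With \eqref{slope} we get $1/m\leq|y'|(K-y_{+}^{2}/4)^{1/2}$. As $y$ is monotone,
integration gives
$$(1-8\ep)\log\Sigma=\int_{m_{0}}^{1/R}\frac{dm}m
\leq\int_{-R_{0}}^{2\sqrt K}\Big(K-\frac{y_{+}^{2}}4\Big)^{1/2}dy
=\frac\pi2K+R_{0}\sqrt K .\qedhere$$
\end{proof}

\begin{proof}[{\bf Proof of Proposition \ref{pkey}}]
Put
$$A=(1-9\ep)\frac2\pi\log\Sigma,\qquad\Gamma=\int_{0}^{1/2}\av{\tau g^{2}}\,dm,\qquad
\Pi=\int_{0}^{\mu}\av{\tau\rho^{2}}\,dm .$$
Also let $\nu=\min\{\mu,\pi/2\}$ and $\varsigma(a)=\int_{0}^{a}\sin^{2}m\,dm$. We apply
Proposition \ref{pmono}, with $m_{1}$ a point where the maximum in Proposition \ref{ptail}
is attained. If $m_{2}\geq1$, then $\beta\geq1$ on $(0,1/2]$. Hence
$$\cN\geq A\ \ \mbox{on }[1/R,\mu],\qquad\cN\geq A+\Gamma\ \ \mbox{on }[1,\mu].$$
Since $\av{\tau|\psi|^{2}}=\cN\sin^{2}m$ and $\int_{1}^{\nu}\sin^{2}m\,dm\geq1/6$,
$$\int_{0}^{\nu}\av{\tau|\psi|^{2}}\,dm\geq A\varsigma(\nu)+\frac\Gamma6-1,\qquad
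\int_{0}^{\mu}\av{\tau|\psi|^{2}}\,dm\geq A\varsigma(\mu)-1 .$$
We apply Lemma \ref{lwirt} to $g$, and use that $\Delta(\rho)\geq0$. With the first of
these two bounds we get
$$\int_{0}^{\mu}\av{\tau g^{2}}\,dm
\leq C_{1}\Big(\cK-\int_{0}^{\nu}\av{\tau|\psi|^{2}}\,dm+\frac\Gamma6\Big)
\leq C_{1}\big(\cK-A\varsigma(\nu)+1\big).$$
Subtracting this from the second bound,
$$C_{1}\cK+\Pi\geq A\big(C_{1}\varsigma(\nu)+\varsigma(\mu)\big)-O(1).$$
Now $\varsigma(\nu)\geq\pi/4-\ep$, and $\sin^{2}m\geq3/4$ between $\nu$ and $\mu$.
Therefore
\begin{equation}\label{half}
C_{1}\cK+\Pi\geq A\Big((C_{1}+1)\Big(\frac\pi4-\ep\Big)
+\frac38\min\{(\mu_{l}-\pi)_{+},1\}\Big)-O(1).
\end{equation}

By reflection, \eqref{half} also holds for the right half of the core. The left half
occupies the set $\{x\geq x_{l}-3Rr:m(t,x)<\mu\}$. It is disjoint from the right half,
because of (b) and $2\mu\leq\mu_{l}$. Different cores are disjoint because $8Rr<1$. So, by
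\eqref{coord}, the sum of $\Pi$ over the $2J$ halves is at most
$\av{\tau\int\rho_{u}^{3}dx}$. By \eqref{laws} and $E\leq1$, the sum of $\cK$ is at most
$$\Big\langle\tau\int k_{u}\,dx\Big\rangle+O(\delta)
\leq\Big\langle\tau\int\rho_{u}^{3}\,dx\Big\rangle+O(1).$$
We add the inequalities \eqref{half} and divide by $C_{1}+1$. This proves \eqref{window}
with
$$c_{0}=\frac3{2\pi(C_{1}+1)}.$$

Finally we integrate \eqref{window} over the $\sigma_{0}$ that give quiet windows. They
have measure at least $(1-4\ep)\Sigma$. By Fubini's theorem the integral of the left hand
side is at most $\iint\rho_{u}^{3}\,dx\,dt$. This completes the proof.
\end{proof}

\end{document}
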